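# Finite group actions on non-Haken 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite group acts freely on a closed non-Haken hyperbolic 3-manifold. This strengthens a theorem of Cooper and Long. More generally, a finitely generated group is a quotient of the fundamental group of a non-Haken 3-manifold if and only if each of its isometric actions on an $\mathbb R$-tree has a fixed point.

&nbsp;

A closed orientable irreducible 3-manifold is *non-Haken* if it contains no two-sided incompressible surface of positive genus. Such a manifold is a rational homology sphere. Cooper and Long [CL] proved that every finite group acts freely on a hyperbolic rational homology sphere, and their theorem has been refined by Paoluzzi and Porti [PP] and by Sawin and Wood [SW]. These results control homology, so they exclude only nonseparating surfaces. They leave open whether a free action of a sufficiently complicated finite group forces a separating incompressible surface. Agol [Ag] and Li [Li] constructed non-Haken manifolds of large Heegaard genus and of large Heegaard distance, but their arguments give no control of finite covers. We will show that no finite group forces an incompressible surface. The same construction determines which groups are quotients of non-Haken 3-manifold groups. It also shows that every non-Haken manifold is the target of degree one maps from infinitely many non-Haken hyperbolic manifolds. The first nontrivial degree one maps between non-Haken hyperbolic manifolds were found by Boileau and Wang [BW].

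We begin with some terminology. Trees are simplicial unless they are called $\mathbb R$-trees, and actions on them are without inversions. An element or a subgroup is *elliptic* if it fixes a point. A group has *property FA* if it is elliptic in every action on a tree, and *property F$\mathbb R$* if it is elliptic in every isometric action on an $\mathbb R$-tree. A subspace *carries* a connected space $X$ if it is connected and its fundamental group maps onto $\pi_1X$. Its preimage in any connected cover of $X$ is then connected. A *lift* of a subspace is a component of its preimage.

**Theorem 1.** *Let $Q$ be a finitely generated group, let $Q_0$ be a subgroup of finite index with property F$\mathbb R$, and let $\alpha\in H_3(Q;\mathbb Z)$. Then there are infinitely many closed oriented hyperbolic 3-manifolds $M$ with an epimorphism $\rho:\pi_1M\to Q$ such that $\rho_*[M]=\alpha$ and the cover of $M$ corresponding to $\rho^{-1}(Q_0)$ is non-Haken.*

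**Corollary 2.** *Every finite group acts freely, by orientation preserving isometries, on infinitely many closed non-Haken hyperbolic 3-manifolds.*

**Corollary 3.** *Given oriented non-Haken manifolds $N_1,\dots,N_r$, there are infinitely many non-Haken hyperbolic manifolds which admit a degree one map to each $N_i$.*

**Remark.** (1) By Morgan and Shalen [MS], the fundamental group of a non-Haken manifold has property F$\mathbb R$. This property passes to quotients, so the hypothesis on $Q_0$ is necessary. Taking $Q_0=Q$ gives the characterization in the abstract. For example, every discrete group with Kazhdan's property (T) is a quotient of a non-Haken hyperbolic 3-manifold group.

(2) The manifold $M$ depends on $Q_0$, and we obtain no lower bound for its injectivity radius. The theorem does not decide whether non-Haken manifolds can have arbitrarily large injectivity radius.

(3) As in [Ag] and [Li], we twist along curves on surfaces and apply a theorem of Hatcher. This makes certain pieces of the manifold elliptic in every action on a tree. The difficulty is that the covering group permutes the pieces, and different pieces may fix different points. We glue them so that the group of each piece is generated by what it shares with suitable majorities of its neighbors. The pattern of gluing is chosen so that these majorities force all the fixed points to agree.

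&nbsp;

We need two lemmas about twisting. The first uses Hatcher's theorem [Ha] in the form given by its proof. For a compact oriented irreducible 3-manifold $X$ bounded by tori, there are finitely many subspaces of $H_1(\partial X;\mathbb R)$, isotropic for the intersection form, with the following property. The boundary of any two-sided incompressible and $\partial$-incompressible surface can be oriented, coherently on each torus, so that its class lies in one of them.

**Lemma 4.** *Let $X$ be a compact oriented 3-manifold bounded by tori, with bases $\mu_i,\lambda_i$ such that $\mu_i\cdot\lambda_i=1$. Let $X_k$ be obtained by filling every torus along $\mu_i+k\lambda_i$. For all but finitely many integers $k$, the cores of the filling solid tori are elliptic in every action of $\pi_1X_k$ on a tree.*

*Proof.* Fix a system of spheres which cuts $X$ into punctured irreducible manifolds. Suppose some core is not elliptic in an action on a tree $T$. Choose an equivariant map from the universal cover of $X_k$ to $T$ which is constant on meridian disks of the lifted solid tori, and which sends each lifted core either to a vertex or homeomorphically onto an axis. The preimage of the midpoints of edges gives a two-sided surface in $X$ with nonempty boundary, of slopes $\mu_i+k\lambda_i$.

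Surgery of this surface along a disk in $\operatorname{Int}X$ can be realized by changing the map near the disk. We may therefore assume that the surface misses the spheres and is incompressible in the irreducible pieces. No component is a boundary parallel annulus, for otherwise two points on a non-elliptic lifted core would have the same image. Hence every component with boundary is also $\partial$-incompressible.

Thus a nonzero class $\sum n_i(\mu_i+k\lambda_i)$ lies in one of finitely many isotropic subspaces. If this happens for infinitely many $k$, we can find $k\ne k'$ with the same subspace, and with $n_i,n_i'$ of the same sign or both zero for each $i$. The two classes have intersection number $(k'-k)\sum n_in_i'\neq0$, a contradiction. $\square$

A *level link* in $F\times I$ is a union of simple closed curves on distinct interior levels, framed by those levels. The result of $1/k$ surgery on all its components is again a product, because the surgery reglues the levels by Dehn twists. Each level curve is homotopic to the core of its surgery torus.

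We will use two standard facts about trees [Se]. If $a$, $b$ and $ab$ are elliptic, then so is $\langle a,b\rangle$. If finitely many subgroups have pairwise common fixed points, then they generate an elliptic subgroup.

**Lemma 5.** *For every compact connected orientable surface $F$ with boundary there is a level link in $F\times I$ with the following property. After $1/k$ surgery on it, for any $k$, the fundamental group is elliptic in every action on a tree in which the cores are elliptic.*

*Proof.* We induct on the genus, and then on the number of boundary circles. We always include the boundary parallel curves in the link. These suffice for a disk, an annulus or a pair of pants. In the other cases we choose two simpler subsurfaces $F',F''$, and put their links below and above the middle level respectively. Then $\pi_1F'$ and $\pi_1F''$ are elliptic subgroups of the group of the middle level.

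If $F$ has positive genus, cut it along either of two curves $a,b$ meeting once to get $F'$ and $F''$. We can write $\pi_1F=\langle a,b,E\rangle$, where $[a,b]\in E$ and both $\langle a,E\rangle$ and $\langle b,E\rangle$ are elliptic. If $a$ and $b$ had disjoint fixed sets, so would $a$ and $bab^{-1}$. But these both lie in $\langle a,E\rangle$. Hence $a,b,E$ have pairwise common fixed points.

If $F$ is planar, let $x_1,\dots,x_j$ be standard boundary generators with product 1, where $j\ge4$, and put $E=\langle x_4,\dots,x_j\rangle$. Take $\pi_1F'=\langle x_1x_2,x_3,E\rangle$ and $\pi_1F''=\langle x_1,x_2x_3,E\rangle$. Any two of $x_1,x_2,x_2x_3$ have a common fixed point, so $x_1$ and $x_3$ have one. Therefore $\pi_1F=\langle x_1,x_3,E\rangle$ is elliptic. $\square$

We next describe the pattern in which the pieces will be glued. A *network* is a set of *nodes*, each having finitely many *ports*. Each port $p$ has a positive integer weight $|p|$. The ports are partitioned into pairs, called *edges*, and quadruples, called *switches*. The ports in an edge or switch have the same weight and belong to distinct nodes, which are called *neighbors*. Each node is of one of three types, and has certain *deciding sets* of ports.

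- A *sum node* has a distinguished set of ports, its *input*, with more than half of the total weight. The input is the only deciding set.
- A *majority node* has three disjoint sets of ports, its *inputs*, of the same total weight $b$. Its other ports have total weight less than $b$. The union of any two inputs is a deciding set.
- A *relay* has two *heavy* ports of equal weight, one *light* port of weight 1, and no others. We regard these as three inputs. Either heavy port together with the light port is a deciding set.

Ports not in an input are *outputs*. Only heavy ports of relays may belong to switches. Note that a deciding set always has more than half of the total weight of its node.

Let $U$ be a set of neighbors of a node $v$. A port of $v$ *faces* $U$ if it lies in an edge whose other node is in $U$, or in a switch at least two of whose other three nodes are in $U$. We say that $U$ *captures* $v$ if all the ports in some deciding set face $U$. A black and white coloring of the nodes is *stable* if no node is captured by its neighbors of the opposite color.

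From now on $Q$, $Q_0$ and $\alpha$ are as in Theorem 1. A *$Q$-network* is a network on which $Q$ acts, freely and with finitely many orbits on nodes, edges and switches, so that the four nodes of each switch lie in different orbits. A coloring is *admissible* if it is not constant and any two $Q_0$-translates of the set of black nodes are equal or disjoint.

Fix a normal subgroup $Q_1$ of finite index in $Q$ which lies in every subgroup of $Q_0$ of index at most 2.

**Lemma 6.** *There is a list $q_1,\dots,q_N$ of elements of $Q$, with $N$ even, which meets all cosets of $Q_1$ equally often and has the following property. Let $H$ be a subgroup of $Q_0$ of index at least 3, possibly infinite, and let $x\in Q$. Then any union of at most $[Q:Q_0]$ cosets $Hy$ contains fewer than half of $xq_1,\dots,xq_N$.*

*Proof.* Put $\nu=[Q:Q_0]$. Let $S$ be a finite symmetric generating set of $Q$ containing 1, and let $P$ be the corresponding averaging operator on $\ell^2(H\backslash Q)$. The distribution $p=P^{2t}\delta_{Hx}$ satisfies
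$$\langle p,(1-P^2)p\rangle\le\max_{0\le\lambda\le1}\lambda^{2t}(1-\lambda)\le \frac1{2t}.$$
So its values at adjacent vertices of the Schreier graph differ by at most $|S|/\sqrt t$. Every ball of radius $3\nu$ in this graph has at least $3\nu$ vertices. Hence $p\le 1/(3\nu)+3\nu|S|/\sqrt t$ everywhere.

Choose $t$, independently of $H$ and $x$, so that this bound is less than $1/(2\nu)$. List twice each product of a word of length $2t$ in $S$ with a member of a fixed set of coset representatives for $Q_1$. $\square$

In the next lemma, an edge of a graph may have one free end, in which case it is called a *leg*. The use of a long periodic graph with a bounded number of extra legs is similar to spatial coupling in coding theory [KRU].

**Lemma 7.** *For each even $N$ there is an integer $\Omega$ with the following property. For every $m$ there is a finite 4-valent graph $\Delta_m$ without loops, having $m$ legs with each label $1,\dots,N$ and at most $\Omega$ other legs, labeled 0. If $J\subset\{1,\dots,N\}$ has $N/2$ elements, and a set of edges*

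*(i) contains the legs with labels in $J\cup\{0\}$, and*

*(ii) contains all four edges at a vertex whenever it contains two of them,*

*then it contains every edge.*

*Proof.* Draw $N$ vertical strands with 4-valent vertices in the pattern of the comparisons of a bubble sort. Join the $i$-th top end to the $(N+1-i)$-th. This is a graph $\Delta$ whose legs are the $N$ bottom ends. Given $J$, write 1 on the legs in $J$ and 0 on the others, and sort these values upwards. Direct the segments carrying 1 upwards and those carrying 0 downwards. These directions match at the top. We obtain an orientation in which each vertex has two incoming edges, and the incoming legs are those in $J$. Call any such orientation a *$J$-orientation*.

Give the edges of $\Delta$ other than the legs reference directions, and assign distinct powers of 2 to them. This defines a cocycle $\omega$ which is nonzero on every simple cycle. Choose a $J$-orientation which maximizes the sum of the values of $\omega$ on the directed edges. Reversing a directed simple cycle gives another $J$-orientation, so $\omega$ is positive on every directed simple cycle, hence on every directed closed path. The lifted orientation of the infinite cyclic cover defined by $\omega$ therefore has no directed cycle.

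Let $\Delta_m$ consist of the vertices in $m$ consecutive sheets of this cover, with all incident edges. Edges leading to other sheets become legs labeled 0. Their number is at most $\Omega=2\sum|\omega(e)|$. Order the vertices compatibly with the lifted orientation. The two incoming edges at a vertex are legs as in (i) or come from earlier vertices, so the result follows by induction. $\square$

**Lemma 8.** *There is a $Q$-network with no stable admissible coloring.*

*Proof.* Let $\mathcal G$ be a set of representatives for the nontrivial cosets of $Q_1$. For each $x\in Q$ take a sum node $h_x$, called a *hub*. For each $x\in Q$ and $g\in\mathcal G$ take a majority node $c_{x,g}$, called a *tie-breaker*. The group acts by left multiplication on $x$. The first input of $c_{x,g}$ is an edge to $h_x$, and the second is an edge to $h_{xg}$. For each $(x,g)$ we also join $c_{x,g}$ to $c_{xg,g}$ by an edge. The two ports of such edges at $c_{x,g}$ form its third input.

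We define a function $f$ with values in $\{\text{black},\text{white}\}$. Its variables are the colors of the $h_{q_i}$ and the $c_{q_i,g}$, with separate variables for different indices $i$. Give each tie-breaker variable one vote, and each hub variable a fixed number of votes exceeding the number of tie-breaker variables. If one color has more votes, that color is the value of $f$.

A $Q_1$-invariant coloring of the hubs and tie-breakers is determined by its values on the variables, and all its $Q$-translates have the same vote. Call it *reversible* if some translate is the opposite coloring. On tied assignments we can choose $f$ so that opposite assignments get opposite values, and so that $f$ is constant on the $Q$-orbit of each nonreversible $Q_1$-invariant coloring. Then $f$ is monotone and commutes with reversal of colors. Moreover, at least half of the hub variables always have the color given by $f$.

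A monotone function commuting with reversal is a composition of three-variable majorities [Po]. Indeed, with at most two variables it is a projection, and otherwise it is the majority of
$$f(y_2,y_2,y_3,\dots),\qquad f(y_1,y_3,y_3,\dots),\qquad f(y_1,y_2,y_1,\dots).$$
So $f$ is computed by a rooted ternary tree of majority nodes, with $\ell$ leaves, say. For each $x\in Q$ add a copy of this tree, with root $r_x$, whose leaves are the appropriate nodes $h_{xq_i}$ and $c_{xq_i,g}$. Each edge of the tree is an input of the parent and an output of the child.

Fix $m>(4|\mathcal G|+1)\ell(\Omega+2)$. For each $x$ add a copy of $\Delta_m$, with a switch for each vertex and a relay for each edge. The heavy ports of a relay correspond to the ends of its edge. Join the free end of a leg labeled $i\ge1$ to $h_{xq_i}$, and that of a leg labeled 0 to an output of $r_x$. Join every light port in this copy to an output of $r_x$. The input of a hub consists of its $Nm$ edges to relays.

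It remains to assign weights. Choose $a$ larger than the depth of the ternary tree and the number of edges of $\Delta_m$. Heavy ports have weight $a$, so the outputs of a root have total weight less than $(\Omega+1)a$. Edges from depth $j$ to depth $j+1$ in a ternary tree have weight $(\Omega+1)a+j$, the root having depth 0. The leaf edges at any hub or tie-breaker then have total weight at most $b=\ell(\Omega+2)a$. Edges between tie-breakers have weight $b$, and edges from tie-breakers to hubs have weight $2b$. The outputs of a hub have total weight at most $(4|\mathcal G|+1)b<Nma$. We have thus defined a $Q$-network.

Suppose it has a stable admissible coloring. By stability, the color of $r_x$ is the value of $f$ on its leaves. Let $H$ be the stabilizer in $Q_0$ of the black set. We claim that all roots have the same color.

If $[Q_0:H]\ge3$, then by admissibility the indices of the black hubs form a union of at most $[Q:Q_0]$ cosets $Hy$. By Lemma 6 every root is white. If $[Q_0:H]\le2$, the coloring is $Q_1$-invariant, and it suffices to show that it is not reversible on hubs and tie-breakers. If it were, some $g\in\mathcal G$ would reverse it. Then $c_{g,g}$, $c_{g^{-1},g}$ and one of $h_1,h_g$ would have the color opposite to that of $c_{1,g}$, and would capture it. This proves the claim.

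Call the common color of the roots the winning color. For each $x$, at least $N/2$ of the $h_{xq_i}$ have the winning color. By stability, the relays of the winning color in the corresponding copy of $\Delta_m$ satisfy (i) and (ii) of Lemma 7. Hence all relays have the winning color. Stability now gives the same conclusion for the hubs, then for the tie-breakers, and then for the nodes of the ternary trees. So the coloring is constant, a contradiction. $\square$

We now construct the pieces. Embed the complete graph on four vertices in the equatorial sphere of $S^3$, and let $B_0$ be its exterior. (This is the $A$-region of [Ag].) Its boundary consists of four pairs of pants $R_i$, one for each vertex, and six annuli $A_{ij}$, one for each edge. The upper half of $B_0$ is a ball which meets each $R_i$ and each $A_{ij}$ in a disk. From the Wirtinger presentation, $B_0$ is carried by $R_i\cup A_{ij}\cup R_j$. It is also carried by the upper half together with the three annuli of any triangle.

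Let $\gamma$ be a positive multiple of 3. Send the meridians of the directed edges $12,23,31$ to $1,2,3$ in $\mathbb Z/(2\gamma+1)$. The other meridians go to $\pm1$ or $\pm2$, so all six go to generators. The associated cyclic cover $B$ is the *block of genus $\gamma$*. The preimages of $R_i$ and $A_{ij}$ are connected, and we keep the same names for them. Each *face* $R_i$ has genus $\gamma$ and three boundary circles.

A *half-block* is a lift to $B$ of the upper half of $B_0$. For distinct $i,j\le3$, an *$ij$-seam* is a lift to $B$ of the equatorial arc which runs from $R_i$ across $A_{i4}$, $R_4$ and $A_{j4}$ to $R_j$.

**Lemma 9.** *(i) The union of $R_i$, $R_j$ and any $ij$-seam, or any spanning arc of $A_{ij}$, carries $B$.*

*(ii) If $\gamma\ge9$, there are nine seams, three of each type, whose union does not separate $R_4$.*

*(iii) Let $\widetilde B$ be a connected regular cover of $B$ whose deck group acts on a tree. Choose three faces, and assign vertices of the tree equivariantly to their lifts. Each lifted half-block meets one lift of each of these faces. The median of the three assigned vertices is the same for all lifted half-blocks, and so is fixed by the deck group.*

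*Proof.* (i) The surface $R_i\cup A_{ij}\cup R_j$ carries $B$, since this holds in $B_0$. A seam lies in a half-block, and is homotopic there to a spanning arc of $A_{ij}$, with its ends staying in $R_i$ and $R_j$.

(ii) Choose the seams one at a time. After at most eight nonseparating cuts, the surface still has positive genus. Cutting along separating arcs does not reduce the total genus, whereas all the seams of one type cut $R_4$ into an annulus. So a nonseparating seam of any given type remains.

(iii) Say the faces are $R_1,R_2,R_3$, and the vertices at a lifted half-block are $z_1,z_2,z_3$. The deck group is transitive on the lifts of $A_{ij}$, so the three distances $d(z_i,z_j)$ do not depend on the half-block. They determine the position of the median on $[z_i,z_j]$. Hence two lifted half-blocks which meet the same lift of $A_{12}$, $A_{23}$ or $A_{31}$ have the same median. The union of the lifted half-blocks and the lifts of these annuli is connected. $\square$

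In a connected orientable surface of positive genus, any two boundary points can be joined by a nonseparating arc, and cutting along it lowers the genus by at most one. We will use this repeatedly.

**Lemma 10.** *Let $v$ be a node and $s$ a large multiple of 3. There is a compact connected oriented 3-manifold $C_v$ with a framed link $L_v$ in its interior, disjoint connected surfaces $P_p\subset\partial C_v$ for the ports $p$ of $v$, and disjoint arcs in $\partial C_v$ joining these surfaces, called corner arcs, such that the following hold.*

*(i) $P_p$ has genus $s|p|$. It has one boundary circle if $p$ is in an edge, and three if $p$ is in a switch.*

*(ii) Removing the $P_p$ and thin bands about the corner arcs from $\partial C_v$ leaves a connected surface $O_v$ of genus at least $s-10$.*

*(iii) If $v$ is a relay, three corner arcs join each heavy port to the light port. If the heavy port is in a switch, they end on its three different circles.*

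*Moreover, after $1/k$ surgery on $L_v$, for any $k$:*

*(iv) The surfaces of any deciding set, together with the corner arcs between them, carry $C_v$. For a relay, any one of the three arcs suffices.*

*(v) $\pi_1C_v$ is elliptic in every action on a tree in which the surgery cores are elliptic.*

We call $C_v$ a *cell* and $O_v$ its *free surface*, and we also refer to the $P_p$ as ports.

*Proof.* For a sum node with input of weight $b$, let $C_v=F\times I$, where $F$ has genus $sb$ and one boundary circle. Call $F\times0$ the *input face*.

For a majority node or a relay, the inputs have weights $a,a,b$ with $a\ge b$. Take the block of genus $sb$. For $1\le i<j\le3$ attach $S_{ij}\times I$ by identifying $\partial S_{ij}\times I$ with $A_{ij}$. Here $S_{13}$ and $S_{23}$ are disks, and $S_{12}$ has genus $s(a-b)$ and one boundary circle. This enlarges $R_1,R_2,R_3$ to *input faces* $F_1,F_2,F_3$ of genera $sa,sa,sb$, each with one boundary circle. For each pair of inputs forming a deciding set take three seams, as in Lemma 9(ii). Two input faces and one seam between them carry $C_v$, by Lemma 9(i) and because each $S_{ij}\times I$ has an end in one of the two faces.

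In each input face, place the ports of that input and join them in a chain by corner arcs, so that the face is a regular neighborhood of the chain. Extend the chosen seams disjointly to the first port of each chain. These are the remaining corner arcs. Place the output ports outside the input faces and away from the seams. They use up genus at most $s(b-1)$.

If a heavy port is in a switch, enlarge it by two nonseparating bands in the free surface, splitting its boundary into three circles with one corner arc on each. This does not change its genus. We have made at most ten cuts along seams and bands, so (i)–(iii) hold.

Let $L_v$ consist of the links of Lemma 5 in disjoint collars of the input faces. After surgery each collar is a product, and is still carried by its chain of ports. This gives (iv). By Lemma 5 the collars are elliptic, which proves (v) for a sum node.

In the other cases, work in the copy of the unsurgered cell inside the collars, and choose fixed vertices equivariantly for the lifts of its input faces. Let $z_1,z_2,z_3$ be the vertices at a lifted half-block. By Lemma 9(iii) the group of the block fixes their median. The group of the adjacent lift of $S_{ij}\times I$ fixes $z_i$ and $z_j$, so it fixes the median too. These groups generate $\pi_1C_v$. $\square$

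Fix the network of Lemma 8. Choose a connected, locally finite, $Q$-invariant graph on its nodes in which neighbors are adjacent, and use it to measure distances between nodes. Fix $n\ge2$, and let $s$ be a large multiple of 3. All choices below are made equivariantly.

Take a cell for each node. For each edge, attach a product $P_p\times I$ to its two ports. For each switch of weight $a$, attach a block of genus $sa$ to its four ports along the faces. For each ordered quadruple of nodes of diameter at most $n$, with repetitions allowed, attach a ball along four disks in the corresponding free surfaces, and remove these disks from the free surfaces. We obtain a connected oriented 3-manifold with a free $Q$-action.

On its boundary choose the following disjoint arcs, called *connectors*. Each has both ends on boundaries of free surfaces.

- One spanning arc in each annulus $\partial P_p\times I$ of an edge, and in each annulus $A_{ij}$ of a switch.
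- Each corner arc, continued at both ends across the adjoining annuli.
- Six arcs on each ball, joining its four disks in pairs.

For every ordered pair of distinct connectors joining the same two cells $C_u\ne C_v$, join parallel copies of them by an arc in $O_u$ and an arc in $O_v$ to form a closed curve. For every connector with both ends at one cell, close up a parallel copy by an arc in that free surface. The number of arcs needed in each free surface is finite and independent of $s$. So for large $s$ we can choose them disjoint, with connected complement $O_v^*$ in $O_v$.

Attach 2-handles along all these curves. Call the result $\widehat Y_s$, and put $Y_s=\widehat Y_s/Q$. Each component of the complement of the attaching curves contains some $O_v^*$, and those of adjacent nodes are joined across a ball. Hence $\partial\widehat Y_s$ is connected. In other words, $\partial Y_s$ is connected and $\pi_1\partial Y_s\to Q$ is onto.

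The next lemma uses the stabilization argument of Livingston [Lv].

**Lemma 11.** *For some $s$, a handlebody can be attached to $Y_s$ so that the classifying map $Y_s\to BQ$ extends to the resulting closed manifold, and the extension represents $\alpha$.*

*Proof.* Collapse the cells, switch blocks and balls to vertices, product neighborhoods of the gluing surfaces to edges, and the 2-handles to their cores. This maps $Y_s$ to a 2-complex $Z$ through which the classifying map factors. We take the map to be constant on each $O_v^*$.

The attaching curves, the connectors and the boundary circles of ports and disks form a graph whose size, modulo $Q$, is independent of $s$. Its complementary regions are disks and the surfaces $O_v^*$. So for infinitely many $s$ the whole pattern is the same, apart from the genera of the $O_v^*$, which tend to infinity. Fix one such $s$. For large $s'$ in this set, $\partial Y_{s'}$ with its map to $Z$ is obtained from $\partial Y_s$ by adding handles, on which the map is constant, inside the $O_v^*$.

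Represent $\alpha$ by a map from a closed connected oriented 3-manifold $V$, and let $W=(-Y_s)\#V$. Then $Y_s\cup W$ represents $\alpha$. Take a Heegaard splitting of $W$ into a handlebody and a boundary collar with 1-handles. By stabilizing, we may use any sufficiently large number of 1-handles. Since $\pi_1\partial Y_s\to Q$ is onto, we can slide each 1-handle so that both feet lie in a prescribed $O_v^*$ and its core maps to a null-homotopic loop in $BQ$. We may then make the map constant on it.

In this way $Y_s$ together with the 1-handles has the same boundary as $Y_{s'}$, with the same map to $Z$. Replace it by $Y_{s'}$. The homology class changes by the image of a 3-cycle in the 2-complex $Z$, which is zero. $\square$

In the closed manifold of Lemma 11, perform $1/k$ surgery on all the links $L_v$, and call the result $M_n$. The map to $BQ$ is constant on cells, so we still have an epimorphism $\rho:\pi_1M_n\to Q$ with $\rho_*[M_n]=\alpha$. Put $\Gamma_n=\rho^{-1}(Q_0)$. The links lift homeomorphically to the finite cover corresponding to $\Gamma_n$. By Lemma 4, applied to the exterior of their preimage, we can choose $k$ so that all lifted cores are elliptic in every action of $\Gamma_n$ on a tree. By Lemma 10(v), so are the groups of all the cells.

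**Lemma 12.** *If $\Gamma_n$ does not have property FA, there is a nonzero symmetric $Q_0$-invariant function $w$ on pairs of nodes at distance at most $n$, with $w(v,v)=0$, such that*

*(i) its values on any quadruple of diameter at most $n$ are the distances between four points of a tree;*

*(ii) if $U$ captures $v$, then $w(u,u')=w(u,v)+w(v,u')$ for some $u,u'\in U$, possibly equal.*

*Proof.* Let $\Gamma_n$ act on a tree $T$ with no fixed point. After subdividing, we may assume that vertices in the same orbit are at even distance. A *labeling* is a $\Gamma_n$-equivariant assignment of vertices of $T$ to the lifts of cells in the universal cover of $M_n$. Labelings exist because the cells are elliptic.

Given a labeling and a connector from $C_u$ to $C_v$, let $w(u,v)$ be the distance between the labels at the ends of a lift of the connector. Because of the 2-handles, this does not depend on the connector, and $w(v,v)=0$. A lift of a ball meets four lifted cells, which gives (i). By Lemma 9(i), the cells and connectors carry the $Q$-cover of $M_n$. So if $w$ were zero, the labeling would be constant and $\Gamma_n$ would fix a vertex.

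Define the *length* of an edge with nodes $u,v$ to be $w(u,v)$. Define the length of a switch with nodes $u_1,\dots,u_4$ to be the largest of the three sums $w(u_i,u_j)+w(u_k,u_l)$ with $\{i,j,k,l\}=\{1,2,3,4\}$. Choose the labeling to minimize the sum of weight times length, taken over the $Q_0$-orbits of edges and switches. We show that (ii) holds.

Fix a lift $\widetilde C$ of $C_v$, with label $z$. To each lift $\widetilde P\subset\widetilde C$ of a port we associate a *target* $t(\widetilde P)\in T$. For a port in an edge, it is the label at the other end of the lifted product. For a port in a switch, it is the median given by Lemma 9(iii) for the other three faces of the lifted block. If $z_1,z_2,z_3$ have median $t$, then
$$\max_{\{i,j,k\}=\{1,2,3\}}\big(d(z,z_i)+d(z_j,z_k)\big)=d(z,t)+\sum_i d(t,z_i).$$
Thus in both cases the length is $d(z,t(\widetilde P))$ plus a term which does not involve $z$.

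Suppose $U$ captures $v$ by a deciding set $D$, and that
$$w(u,u')<w(u,v)+w(v,u')\quad\text{for all }u,u'\in U. \tag{$*$}$$
In particular $w(u,v)>0$ for $u\in U$. Call a boundary circle of a port in $D$ *good* if the adjoining annulus leads to a node of $U$.

Let $\widetilde P\subset\widetilde C$ be a lift of a port in $D$, and let $z'$ be the label at the far end of a lifted annulus attached to $\widetilde P$ along a good circle. We claim that $t(\widetilde P)\ne z$, and that $[z,t(\widetilde P)]$ and $[z,z']$ begin with the same edge of $T$. For a port in an edge this is clear. For a port in a switch, take a lifted half-block meeting the annulus. The distances between its four labels are given by $w$. Besides $z'$, a second label $z''$ comes from $U$. By $(*)$, the segments $[z,z']$ and $[z,z'']$ begin with the same edge. The target lies on $[z',z'']$, which proves the claim. Denote this first edge by $\delta(\widetilde P)$.

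A corner arc with both ends on good circles extends to a connector between nodes of $U$. By $(*)$ and the claim, $\delta$ takes the same value at the two ends of each lift of that arc in $\widetilde C$. By Lemma 10(iii) and (iv), these arcs and the ports in $D$ carry $C_v$, so their preimage in $\widetilde C$ is connected. Hence $\delta$ is constant, and the stabilizer of $\widetilde C$ fixes the edge $\delta$.

We may therefore move $z$ one step along $\delta$, equivariantly, to obtain a new labeling. Each port in $D$ reduces the corresponding length by one, and each other port of $v$ increases it by at most one. These estimates still add when both nodes of an edge are in the $Q_0$-orbit of $v$, because the length of such an edge is even. Since $D$ has more than half of the total weight, this contradicts minimality. $\square$

*Proof of Theorem 1.* We first show that some $\Gamma_n$ has property FA. If not, Lemma 12 gives a function $w_n$ for each $n$. There are finitely many $Q_0$-orbits of adjacent pairs of nodes, and by the triangle inequality $w_n$ does not vanish on all of them. Rescale so that its maximum on adjacent pairs is 1. Then $w_n(u,v)$ is at most the distance from $u$ to $v$. A subsequence therefore converges pointwise to a nonzero $Q_0$-invariant pseudometric $w$ on the set of all nodes, which satisfies the four-point condition.

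The associated metric space spans an $\mathbb R$-tree on which $Q_0$ acts by isometries [AB]. By hypothesis there is a fixed point. Since there are finitely many orbits of nodes, some node $v_0$ is farthest from it. Color $v$ black if $w(v,v_0)=0$, and white otherwise. This coloring is admissible. By Lemma 8, some node $v$ is captured by the set $U$ of its neighbors of the opposite color.

The pseudometric $w$ satisfies $(*)$ for this $v$ and $U$. If $v$ is white, this is because $w(u,u')=0<w(u,v)$. If $v$ is black, it is because a farthest node cannot lie in the interior of a segment between two nodes. As $U$ is finite, $w_n$ satisfies $(*)$ for some large $n$. This contradicts Lemma 12(ii).

Choose $n$ so that $\Gamma_n$ has property FA, and put $M=M_n$. Then $\pi_1M$ has property FA too, as it contains $\Gamma_n$ with finite index. Neither group splits nontrivially. By Perelman's geometrization theorem, both $M$ and its cover are irreducible and non-Haken, and $M$ is either hyperbolic or Seifert fibered over $S^2$ with at most three exceptional fibers. In the latter case $\pi_1M$ is generated by three elements.

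Finally, apply what we have proved to $Q\times(\mathbb Z/2)^j$, its subgroup $Q_0\times(\mathbb Z/2)^j$, and the image of $\alpha$, and then project to $Q$. This is allowed because a product of two groups with property F$\mathbb R$ has that property: the second factor acts on the fixed subtree of the first. The resulting $\pi_1M$ needs at least $j$ generators. So $M$ is hyperbolic when $j\ge4$, and infinitely many manifolds occur as $j$ increases. $\square$

*Proof of Corollary 2.* Take $Q$ to be the given finite group and $Q_0=1$. Then $Q$ is the deck group of the non-Haken cover in Theorem 1. The ranks of the fundamental groups of these covers are unbounded, since those of the manifolds $M$ are. $\square$

*Proof of Corollary 3.* By [MS] each $\pi_1N_i$ has property F$\mathbb R$, and hence so does their product $Q$. Apply Theorem 1 with $Q_0=Q$ and with $\alpha$ the sum of the images of the classes $[N_i]$. For each $i$ we get a map $M\to B\pi_1N_i$ taking $[M]$ to the image of $[N_i]$.

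If $\pi_1N_i$ is infinite, then $N_i$ is aspherical and this is the required map. If $\pi_1N_i$ is finite, then $B\pi_1N_i$ is obtained from $N_i$ by attaching cells of dimension at least 4. The map is then homotopic to a map into $N_i$ of degree congruent to 1 modulo $|\pi_1N_i|$. Changing it on a ball by a multiple of the covering $S^3\to N_i$ makes the degree equal to 1. $\square$
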